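\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\proj{\mathbb{P}}
\def\Prob{\operatorname{Prob}}
\def\Var{\operatorname{Var}}
\def\vol{\operatorname{vol}}
\def\mZ{\mathcal{Z}}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\s{\sigma}

\begin{document}
\title{\Large\bf Sharp concentration of the volume, curvatures, and Euler characteristic of random real algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
B\"urgisser computed the expected curvature polynomial of a random real projective variety. For Kostlan systems of comparable degrees we determine, up to constants in the exponent, the probability of a deviation of any size from this expectation. The result covers all dimensions, codimensions, and curvature coefficients, as well as the Euler characteristic. We also prove a central limit theorem and find the order of the variance for arbitrary degrees. As an application, the probability that the total Betti number is of the extremal order $d^n$ decays like $e^{-cd^{n+1}}$. This is optimal, and the bound known before was $e^{-cd}$.
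\end{abstract}

\section{Introduction}

\subsection{Expected curvatures of random varieties}

A form $\sum_{|\alpha|=d}\xi_\alpha\binom d\alpha^{1/2}X^\alpha$ in $X_0,\ldots,X_n$ is \emph{Kostlan distributed} if the $\xi_\alpha$ are independent and standard normal. Its law is $O(n+1)$-invariant. For independent forms of this kind, Kostlan~\cite{Ko} and Shub and Smale~\cite{SS} found the expected number of common zeros in real projective space $\proj^n$. Podkorytov~\cite{Po} obtained the expected Euler characteristic of a hypersurface. These results were unified by B\"urgisser~\cite{Bu} as follows.

Let $M\subset S^n$ be a compact submanifold of dimension $m$ and $T(M,\alpha)$ the tube of radius $\alpha$ around it. By Weyl's formula there are numbers $\mu_i(M)$, for even $i\le m$, such that
\[
 \vol T(M,\alpha)=\sum_i\mu_i(M)\,\vol T(S^{m-i},\alpha)
\]
for small $\alpha$. The \emph{curvature polynomial} of $M$ is $\mu(M;T):=\sum_i\mu_i(M)T^i$. For $M\subset\proj^n$ one takes the curvature polynomial of the preimage in $S^n$. Then $\mu_0(M)=\vol M/\vol\proj^m$, and $\chi(M)=\mu(M;1)$ if $m$ is even.

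The \emph{parameter} of an invariant centered Gaussian form $f$ is $\delta:=\E\|\nabla f(x)\|^2/(n\,\E f(x)^2)$, with the gradient taken on $S^n$. For the Kostlan distribution it equals the degree. The main theorem of~\cite{Bu} states that the zero set $Z\subset\proj^n$ of $s\le n$ independent such forms satisfies
\begin{equation}\label{eq:B}
 \E\,\mu(Z;T)\equiv\prod_{\s=1}^s\frac{\delta_\s^{1/2}}{(1-(1-\delta_\s)T^2)^{1/2}}\bmod T^{n-s+1}.
\end{equation}
That paper raises the question of when $\mu(Z;T)$ is close to its expectation.

\subsection{Fluctuations and rare events}

For the volume and the number of roots of Kostlan systems of large degree, variance asymptotics and central limit theorems are due to Letendre and Puchol~\cite{LP} and to Armentano, Aza\"{\i}s, Dalmao, and Le\'on~\cite{A1,A2}. Ancona, Gass, Letendre, and Stecconi~\cite{AGLS} treated all moments, which gives concentration faster than any power of the degree. For the regime $n\to\infty$ see Subag~\cite{Su}. Exponential concentration is known for several models in one variable~\cite{ANW,BDFZ} and for complex hypersurfaces~\cite{SZZ}.

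For the higher curvature coefficients there are central limit theorems for excursion sets of scalar stationary fields~\cite{KV,Mu}; see also~\cite{CLSX}. For random varieties of positive dimension we know of no earlier result on the fluctuations of the Euler characteristic.

Gayet and Welschinger~\cite{GW} discovered that real curves with nearly the maximal number of components are exponentially rare. Diatta and Lerario~\cite{DL} proved that a Kostlan hypersurface has total Betti number at least $\varepsilon d^n$ with probability $O(e^{-c(\varepsilon)d})$. Bounds of the same order for complete intersections are in~\cite{BKL,An}.

\subsection{Main results}

Let $f=(f_1,\ldots,f_s)$ be independent Kostlan forms of degrees
\[
 2\le d_1\le\cdots\le d_s=:d,\qquad\text{and put}\quad\kappa:=d/d_1,\quad Z:=\mZ(f)\subset\proj^n .
\]
We index the curvature coefficients as $\mu_{k-s}$, where $s\le k\le n$ and $k-s$ is even. By~\eqref{eq:B},
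\begin{equation}\label{eq:order}
 (-1)^{(k-s)/2}\,\E\mu_{k-s}(Z)\asymp(d_1\cdots d_s)^{1/2}d^{(k-s)/2},
\end{equation}
which is of order $d^{k/2}$ for bounded $\kappa$. Define
\[
 \varphi_k(t):=t^2\quad(0\le t\le1),\qquad\varphi_k(t):=t^{(n+2)/k}\quad(t\ge1).
\]
In the next three statements, $c,C>0$ depend only on $n$ and an upper bound for $\kappa$.

\begin{theorem}\label{th:main}
Let $\mu=\mu_{k-s}(Z)$. For all $t\ge0$,
\[
 \Prob\{|\mu-\E\mu|\ge t\,d^{k/2}\}\le2\exp(-c\,d^{n/2}\varphi_k(t)).
\]
If $d\ge C$ and $0\le t\le c\,d^{k/2}$, then
\[
 \Prob\{|\mu-\E\mu|\ge t\,d^{k/2}\}\ge c\exp(-C\,d^{n/2}\varphi_k(t)).
\]
The probability is zero for $t>Cd^{k/2}$. If $n-s$ is even, the same statements hold for $\mu=\chi(Z)$ with $k=n$.
\end{theorem}

Thus the upper bound is optimal from the scale of the standard deviation up to the B\'ezout bound. The case $k=s$ concerns the volume, and $s=n$ the number of real solutions.

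\begin{corollary}\label{cor:clt}
For $\mu$ as in Theorem~\ref{th:main} and $d\ge C$, the Kolmogorov distance between $(\mu-\E\mu)/\sqrt{\Var\mu}$ and the standard normal law is at most $Cd^{-n/4}(\log d)^{3n}$.
\end{corollary}

Let $b(Z)$ be the sum of the Betti numbers of $Z$ over any field.

\begin{theorem}\label{th:betti}
For all $t\ge C$,
\[
 \Prob\{b(Z)\ge t\,d^{n/2}\}\le\exp(-c\,d^{n/2}t^{1+2/n}).
\]
If $n-s$ is even and $C\le t\le c\,d^{n/2}$, the reverse inequality holds with $C$ in place of $c$. For all $n,s$, fixed $0<\varepsilon\le c$, and large $d$,
\[
 \exp(-Cd^{n+1})\le\Prob\{b(Z)\ge\varepsilon d^n\}\le\exp(-c\,\varepsilon^{1+2/n}d^{n+1}).
\]
\end{theorem}

For the variance we need no assumption on the degrees.

\begin{theorem}\label{th:var}
There are $c,C>0$, depending only on $n$, such that $\mu=\mu_{k-s}(Z)$ satisfies
\[
 c\,d_1^{-n/2}\le\Var(\mu/\E\mu)\le C\,d_1^{-n/2}.
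\]
The same holds for $\mu=\chi(Z)$ if $n-s$ is even and $d\ge C$.
\end{theorem}

So for fixed $n$, we have $\mu/\E\mu\to1$ in $L^2$ exactly when the smallest degree tends to infinity. We do not determine the sharp tails for unbounded $\kappa$, nor the best constants in the exponents.

\begin{remark}
Unlike~\eqref{eq:B}, these results do not extend to all invariant ensembles. Let $d$ be even, $g$ Kostlan distributed, and $\xi$ an independent standard normal variable. The form $\xi\|X\|^d+d^{-1/4}g$ has parameter of order $\sqrt d$, so its expected zero volume tends to infinity. Since $\max_{S^n}|g|=O(\sqrt{\log d})$ in probability, its zero set is empty with probability tending to one.
\end{remark}

\subsection{Methods of proof}

We write the curvature coefficients as averages of signed counts of critical points on linear sections, in the spirit of Langevin and Shifrin~\cite{LS}. Like Nazarov and Sodin~\cite{NS}, we separate stable from unstable points. The stable ones obey a local B\'ezout bound.

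The main difficulty is to show that many unstable points are much less likely than one, although they may cluster. The key new step is Proposition~\ref{pro:select}. It shows that a fixed proportion of the unstable points impose quantitatively independent conditions on $f$. Its proof extracts roots of a polynomial by $L^2$ estimates, an idea that goes back to Skoda~\cite{Sk} and also underlies the comparison of symbolic and ordinary powers in~\cite{ELS}. A Rice inequality then yields exponential moments on balls. We pass to $\proj^n$ by approximation with finitely dependent variables, a device used in one variable in~\cite{BDFZ}. The lower bounds come from applying~\eqref{eq:B} to ensembles other than Kostlan's.

The geometric preparations are in \S\ref{se:geo}, the deterministic estimates in \S\ref{se:count}, and the local probabilistic estimates in \S\ref{se:local}. In \S\ref{se:proof} we treat comparable degrees and in \S\ref{se:var} arbitrary degrees. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $n$ unless we say otherwise.

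\section{Background from differential and integral geometry}\label{se:geo}

\subsection{Curvature measures}

We use two facts recalled in~\cite[\S2]{Bu}. First, $\mu_i(M)$ is a positive constant times the integral, over the unit normal bundle $NM$, of the $i$th elementary symmetric function of the Weingarten map $L(x,\nu)$. Second, for submanifolds of $\proj^n$ of dimensions $m,m'$ with $m+m'\ge n$, the kinematic formula reads
\begin{equation}\label{eq:kin}
 \int_{O(n+1)}\mu(M\cap gM';T)\,dg\equiv\mu(M;T)\,\mu(M';T)\bmod T^{m+m'-n+1}.
\end{equation}

Let $\Lambda\subset\proj^n$ be a uniformly random subspace of dimension $k$, where $s\le k\le n$. Regard $Z\cap\Lambda$ as a submanifold of $\Lambda$. For a function $\psi$ on $\proj^n$ put
\[
 \Phi_k(Z,\psi):=c_k\,\E_\Lambda\int_{N(Z\cap\Lambda)}\psi(x)\det L(x,\nu)\qquad(k-s\text{ even}).
\]
In $\proj^n$, the Weingarten map of $Z\cap\Lambda$ vanishes in the directions orthogonal to $\Lambda$. The two facts therefore allow us to choose $c_k>0$ such that
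\[
 \mu_{k-s}(Z)=\Phi_k(Z,1).
\]
For either parity of $k-s$, define $\Phi_k^+$ in the same way with $|\det L|$, taking $c_k=1$ in the odd case. From now on $\Phi$ stands for $\Phi_k$ or $\Phi_k^+$. Accordingly, $\iota$ stands for $\operatorname{sgn}\det L$ or for $1$.

\subsection{Polar points}

Identify an affine chart with $\R^n$ by $x\mapsto[1:x]$. For $O\in O(n)$ and $y\in\R^{n-k}$, let $\mathrm{Cr}(O,y)$ be the set of nondegenerate critical points of $\langle Oe_1,\cdot\rangle$ on the section $Z\cap O(\R^k\times\{y\})$, at which this intersection is transversal. For $k=s$ these are all transversal points.

\begin{lemma}\label{le:polar}
There is a smooth function $w$ on $O(n)\times\R^n$, independent of $Z$, such that for continuous $\psi$ with compact support in the chart,
\[
 \Phi(Z,\psi)=\int_{O(n)}\int_{\R^{n-k}}\sum_{x\in\mathrm{Cr}(O,y)}\iota(x)\,w(O,x)\,\psi(x)\,dy\,dO .
\]
\end{lemma}

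\begin{proof}
Fix $\Lambda$ transversal to $Z$ and lift it to $S^k$. The Gauss map $(x,\nu)\mapsto\nu\in S^k$ has Jacobian $|\det L(x,\nu)|$. Its differential takes values in the tangent space of the great sphere $S^k\cap x^\perp$.

Let $v(\nu)\in S^{k-1}$ be the Euclidean unit normal of the affine hyperplane $\nu^\perp$ of $\Lambda$. For $x$ in the chart, $v$ maps $S^k\cap x^\perp$ diffeomorphically onto $S^{k-1}$. Its Jacobian $j>0$ is a smooth function of $(\Lambda,x,v)$. Hence $(x,\nu)\mapsto v(\nu)$ has Jacobian $j\,|\det L|$.

Central projection maps geodesics to lines, so the spherical and Euclidean second fundamental forms are proportional. The regular points in the fibre over $v$ are therefore the nondegenerate critical points of $\langle v,\cdot\rangle$. Now apply the area formula and integrate over $\Lambda$, whose law has a smooth density with respect to the Euclidean measure on affine $k$-planes.
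\end{proof}

Rotate so that $O=I$. A critical point $x$ has a unique multiplier $[u]\in\proj^{s-1}$ such that $\sum u_\s Df_\s(x)$, restricted to $\R^k$, is a multiple of $dx_1$. In the chart $u_1=1$, put $F:=\sum u_\s f_\s$ and
\begin{equation}\label{eq:G}
 G(x,u):=(f_1,\ldots,f_s,\partial_2F,\ldots,\partial_kF).
\end{equation}
On each plane $\R^k\times\{y\}$ this is a square system in the $m:=k+s-1$ unknowns $x_1,\ldots,x_k,u_2,\ldots,u_s$. Its regular zeros are called \emph{polar points}, and we put $J:=|\det DG|$.

Polar points correspond to the points of $\mathrm{Cr}(I,y)$ with $u_1\neq0$. Indeed, $DG$ is singular unless $Df$ has rank $s$ on $\R^k$. If it has, then $(v,\dot u)\in\ker DG$ means that $Df(v)=0$ and $D^2F(v,\cdot)+\sum_{\s\ge2}\dot u_\s Df_\s\in\R\,DF$. A nonzero such pair exists exactly when $D^2F$ is degenerate on $\ker Df$. In particular, $\iota$ is constant along continuous families of polar points.

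\subsection{Betti numbers}

\begin{lemma}\label{le:betti}
We have $b(Z)\le C\sum_{k=s}^n\Phi_k^+(Z,1)$.
\end{lemma}

\begin{proof}
Fix a geodesic triangulation of $\proj^n$ in which each simplex lies in an affine chart, and move it by a random $g\in O(n+1)$. Almost surely $Z$ is transversal to all faces. By the Mayer--Vietoris inequalities, $b(Z)\le C\sum_\Delta b(Z\cap g\Delta)$, summed over the closed simplices.

Choose a random linear function on the chart containing $g\Delta$. Almost surely it is a Morse function on the manifold with corners $Z\cap g\Delta$. So $b(Z\cap g\Delta)$ is at most the number of its critical points on all strata~\cite{GM}. On a face of dimension $k$, these are points where a member of a uniformly random pencil of hyperplanes in a uniformly random $\Lambda$ is tangent to $Z\cap\Lambda$. By Crofton's formula for the Gauss map, their expected number is at most $C\Phi_k^+(Z,1)$.
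\end{proof}

\section{Counting polar points}\label{se:count}

\subsection{Local setting}

Put $X(f,\psi):=d^{(n-k)/2}\Phi(\mZ(f),\psi)$. Fix $a\in\proj^n$ and $1\le r\le\sqrt d$, and write $D:=r^2$. We call $\psi\colon\proj^n\to[0,1]$ \emph{admissible for $(a,r)$} if it is supported in the ball of radius $r/(2\sqrt d)$ around $a$ and has Lipschitz constant at most $L_0\sqrt d$. Here $L_0$ depends only on $n$ and is fixed in \S\ref{se:dec}.

We use the rescaled chart $x\mapsto[1:x/\sqrt d]$ in orthonormal coordinates centered at $a$. By invariance,
\[
 f_\s(x)=\sum_{|\alpha|\le d_\s}\xi_{\s\alpha}\binom{d_\s}{\alpha}^{1/2}(x/\sqrt d)^\alpha
\]
with independent standard normal $\xi_{\s\alpha}$. For $z\in\C^n$ put
\[
 \ell(z):=d\log(1+|z|^2/d),\qquad M(f)^2:=1+\sum_{\s,\alpha}2^{-|\alpha|}\xi_{\s\alpha}^2 .
\]
The weight $\ell$ increases with $d$ and satisfies $\ell(z)\le|z|^2$ and $\ell(z+z')\le2\ell(z)+2|z'|^2$. By the Cauchy--Schwarz inequality, $|f_\s(z)|\le Me^{\ell(z)}$. Cauchy's estimates then give
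\begin{equation}\label{eq:growth}
 |\partial^\gamma f_\s(z)|\le CMe^{2\ell(z)}\qquad(|\gamma|\le3).
\end{equation}
Since $\E\exp(M^2/4)\le C$, we have
\begin{equation}\label{eq:M}
 \Prob\{M>e^\tau\}\le C\exp(-e^{2\tau}/4).
\end{equation}

Let $\Gamma$ be a translate of the lattice $r^{-1}\mathbb Z^{n-k}$ and put
\[
 \Omega:=\{(x,u)\mid x\in\R^k\times\Gamma,\ |x|\le r,\ |u_\s|\le2\}.
\]
Let $\cP=\cP(f)$ be the set of polar points in $\Omega$, with $G$ and $J$ formed in the rescaled coordinates.

In Lemma~\ref{le:polar} we write the integral over $y$ as an average over $\Gamma$. We also insert a Lipschitz partition of unity on $\proj^{s-1}$ subordinate to the sets $\{\max_\s|u_\s|<2|u_i|\}$. For admissible $\psi$ this shows that $r^{n-k}X(f,\psi)$ is a sum of $s$ averages, over $O$ and $\Gamma$, of expressions
\begin{equation}\label{eq:S}
 S(f)=\sum_{\zeta\in\cP(f)}\iota(\zeta)\Psi(\zeta),
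\end{equation}
up to rotating coordinates and renumbering the equations. Here $\Psi$ is independent of $f$, supported in $\Omega$, bounded by $C$, and $C$-Lipschitz on each plane. In \S\ref{se:count} and \S\ref{se:local} the order of the equations plays no role, and $d_1$ denotes the smallest degree.

\subsection{Well-conditioned points}

By the \emph{coefficients} of a polynomial $g(z,u)$ we mean the polynomials in $z$ that multiply the monomials in $u$.

\begin{lemma}\label{le:interp}
There is $\beta=\beta(n)$ with the following property. Let $\tau\ge D$ and $M\le e^\tau$. For each $\zeta\in\cP$ there is a real polynomial $g_\zeta(z,u)$, of degree at most $n$ in $u$, such that $|g_\zeta(\zeta)|=J(\zeta)$ and $g_\zeta=0$ on $\cP\setminus\{\zeta\}$. Its coefficients are bounded by $e^{C\tau+\beta\ell(z)}$ on $\C^n$.
\end{lemma}

\begin{proof}
Restrict $G$ to the plane through $\zeta=(x,u)$ and form the Bezoutian
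\[
 B_\zeta(\eta):=\det\int_0^1DG(\zeta+t(\eta-\zeta))\,dt .
\]
The matrix maps $\eta-\zeta$ to $G(\eta)$. So $B_\zeta$ vanishes at the other zeros of $G$ on this plane, and $|B_\zeta(\zeta)|=J(\zeta)$. By~\eqref{eq:growth}, its coefficients satisfy a bound of the stated form.

To remove the other planes, multiply $B_\zeta$ by
\[
 \prod_{i>k}\ \prod_{j=1}^{N}\Big(1-\frac{D(z_i-x_i)^2}{j^2}\Big),\qquad N:=\lfloor2D\rfloor .
\]
Each factor has modulus at most $(N/j)^2(1+|z-x|^2/D)$. Since $D\le d$, each inner product is at most $e^{4D+2\ell(z-x)}$ in modulus.
\end{proof}

The Bezoutians of all polar points on one plane are linearly independent. They have degree at most $Cd$ in $k$ variables and at most $n$ in $u$. So there are at most $Cd^k$ such points. Lemma~\ref{le:polar}, applied in finitely many charts, gives
\begin{equation}\label{eq:bezout}
 \Phi_k^+(Z,1)\le Cd^k .
\end{equation}

\begin{lemma}\label{le:stable}
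If $\tau\ge D$ and $M\le e^\tau$, then at most $C\tau^n$ points $\zeta\in\cP$ have $J(\zeta)\ge e^{-\tau}$.
\end{lemma}

\begin{proof}
Let $q=\lceil C_1\tau\rceil$. Requiring all coefficients to vanish to order $q$ at $z=0$ imposes $N\le Cq^n$ linear conditions. If there were $N+1$ points as in the statement, some combination $g=\sum c_\zeta g_\zeta$ of their polynomials with $\max|c_\zeta|=1$ would meet these conditions.

The coefficients of $g$ are at most $(N+1)e^{C\tau}$ for $|z|\le2r$. By Schwarz's lemma they are smaller by a factor $2^{-q}$ for $|z|\le r$. Evaluating at a point with $|c_\zeta|=1$ gives $e^{-\tau}\le Cq^ne^{C\tau}2^{-q}$. This is false for large $C_1$.
\end{proof}

For a constant $A\ge1$, to be chosen later, define the set of \emph{ill-conditioned} points
\[
 U_\tau=U_\tau(f):=\{\zeta\in\cP\mid J(\zeta)<e^{-A\tau}\}.
\]
Lemma~\ref{le:stable} gives
\begin{equation}\label{eq:split}
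 |\cP|\le C(A\tau)^n+|U_\tau|\qquad\text{if }\tau\ge D,\ M\le e^\tau.
\end{equation}

\begin{lemma}\label{le:perturb}
There is $B=B(n,A)$ such that the following holds. If $M(f),M(f')\le e^D$ and $\|f-f'\|_{C^2(|x|\le r)}\le e^{-BD}$, then
\[
 |S(f)-S(f')|\le e^{-2D}+C|U_D(f)|+C|U_D(f')| .
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be a Lipschitz cutoff with $\gamma=0$ on $[0,1/2]$ and $\gamma=1$ on $[1,\infty)$. Define $\tilde S$ by inserting the factor $\gamma(e^{AD}J(\zeta))$ in~\eqref{eq:S}. Then $|S-\tilde S|\le C|U_D|$.

Along the segment $f_t$ from $f$ to $f'$ we have $M(f_t)\le e^D$. By the implicit function theorem and~\eqref{eq:growth}, a polar point with $J\ge e^{-AD}/2$ moves with speed at most $e^{(C+A-B)D}$. The derivative of $J$ along its path obeys a bound of the same form, and $\iota$ is constant. By Lemma~\ref{le:stable} there are at most $C(AD)^n$ such points at any time. Thus $t\mapsto\tilde S(f_t)$ is Lipschitz with constant $C(AD)^ne^{(C+2A-B)D}$. This is at most $e^{-2D}$ for large $B$.
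\end{proof}

\subsection{Ill-conditioned points}\label{se:ill}

In this subsection we assume $d_1\ge16n$, and constants may depend on an upper bound for $\kappa$. The monotonicity of $\ell$ in $d$ gives
\begin{equation}\label{eq:poly}
 e^{\ell(z)/(8\kappa)}\ge\big(1+|z|^2/(16n\kappa)\big)^{2n}.
\end{equation}
For a finite set $Y\subset\R^n$ and $x\in\R^n$ define
\[
 \rho(x|Y):=\max\{|h(x)|\mid h\in\R[z],\ h|_Y=0,\ |h|\le e^{\ell/(8\kappa)}\text{ on }\C^n\}.
\]
The polynomials $h$ that occur here have degree at most $d_1/4$.

We use the following form of the Ohsawa--Takegoshi theorem~\cite{OT}, obtained by extending across $n$ coordinate hyperplanes in turn. If $\phi$ is plurisubharmonic on $\C^n$ and $\phi(x)>-\infty$, then there is an entire function $h$ with $h(x)=1$ and
\begin{equation}\label{eq:OT}
 \int_{\C^n}\frac{|h(z)|^2e^{-\phi(z)}}{(1+|z-x|^2)^{2n}}\,dz\le Ce^{-\phi(x)} .
\end{equation}

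\begin{lemma}\label{le:root}
Let $q\ge32n\beta\kappa$ be an integer. Suppose that a polynomial $g$ satisfies $|g|\le e^{\beta\ell}$ on $\C^n$ and vanishes to order at least $q$ at every point of $Y$. Then, for real $x$ with $|x|\le r$,
\[
 |g(x)|\le\big(Cr^{2n}\rho(x|Y)\big)^{q/n}.
\]
\end{lemma}

\begin{proof}
We may assume $g(x)\ne0$. Apply~\eqref{eq:OT} with $\phi=\frac{2n}q\log|g|$. Near $y\in Y$ we have $e^{-\phi}\ge\mathrm{const}\cdot|z-y|^{-2n}$, which is not integrable. Hence $h|_Y=0$. The mean value inequality on unit balls and~\eqref{eq:poly} give
\begin{align*}
 |h(z)|^2&\le Cr^{4n}|g(x)|^{-2n/q}\,e^{4n\beta\ell(z)/q}(1+|z|^2)^{2n}\\
 &\le Cr^{4n}|g(x)|^{-2n/q}\,e^{\ell(z)/(4\kappa)} .
\end{align*}
So $h$ is a polynomial. Replacing it by $\frac12(h(z)+\overline{h(\bar z)})$ makes it real and preserves the bound, the zeros on $Y$, and the value $h(x)=1$. Therefore $\rho(x|Y)\ge cr^{-2n}|g(x)|^{n/q}$.
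\end{proof}

\begin{proposition}\label{pro:select}
There is a constant $C_2$ such that the following holds for all sufficiently large $A$. If $\tau\ge D$ and $M\le e^\tau$, then there are $p\ge|U_\tau|/C_2$ points $\zeta_j=(x^j,u^j)\in U_\tau$ with
\[
 \rho(x^j|x^1,\ldots,x^{j-1})\ge J(\zeta_j)^{1/(12n)}\qquad(1\le j\le p).
\]
\end{proposition}

\begin{proof}
Choose such points one after another for as long as possible. No $x^j$ can be repeated, so the process stops. With $Y=\{x^1,\ldots,x^p\}$ we then have
\begin{equation}\label{eq:stop}
 \rho(x|Y)<J(\zeta)^{1/(12n)}\qquad\text{for all }\zeta=(x,u)\in U_\tau .
\end{equation}
Fix an integer $q\ge\max(32n\beta\kappa,36n^2)$. Requiring all coefficients to vanish to order $q$ on $Y$ imposes at most $C_2p$ linear conditions, with $C_2$ independent of $A$. Suppose $|U_\tau|>C_2p$. Then these conditions are met by some
\[
 g=\sum_{\zeta\in U_\tau}c_\zeta J(\zeta)g_\zeta,\qquad\max|c_\zeta|=1 .
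\]
By Lemma~\ref{le:stable},
\[
 \sum_{\zeta\in U_\tau}J(\zeta)\le\sum_{j\ge\lfloor A\tau\rfloor}C(j+1)^ne^{-j}\le Ce^{-A\tau/2}.
\]
For large $A$, the coefficients of $g$ are therefore bounded by $e^{\beta\ell}$, and Lemma~\ref{le:root} applies to them. At a point $\zeta$ with $|c_\zeta|=1$ we obtain from~\eqref{eq:stop}
\[
 J(\zeta)^2=|g(\zeta)|\le CD^qJ(\zeta)^{q/(12n^2)}\le CD^qJ(\zeta)^3 .
\]
Thus $1\le CD^qe^{-AD}$, which is false for large $A$.
\end{proof}

\section{Local probabilistic estimates}\label{se:local}

\subsection{A Rice inequality}

Let $W(\zeta_1,\ldots,\zeta_p)$ be the square root of the determinant of the covariance matrix of $(G(\zeta_1),\ldots,G(\zeta_p))$. It is a continuous function of the points.

\begin{lemma}\label{le:rice}
For all $p\ge1$,
\[
 \E\sum_{\zeta_1,\ldots,\zeta_p\in\cP}\frac{W(\zeta_1,\ldots,\zeta_p)}{J(\zeta_1)\cdots J(\zeta_p)}\le(Cr^{2n})^p .
\]
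\end{lemma}

\begin{proof}
Enlarge $\Omega$ within each plane to an open set $\Omega'$ of total volume at most $Cr^{2n}$. Consider
\[
 I_\varepsilon:=(2\varepsilon)^{-mp}\int_{(\Omega')^p}W\prod_j\mathbf1\{\|G(\zeta_j)\|_\infty\le\varepsilon\}.
\]
The Gaussian density is at most $1/W$, so $\E I_\varepsilon\le(\vol\Omega')^p$. Near a regular zero $\zeta$, the set $\{\|G\|_\infty\le\varepsilon\}$ has volume asymptotic to $(2\varepsilon)^m/J(\zeta)$. Hence the sum is at most $\liminf_{\varepsilon\to0}I_\varepsilon$. Apply Fatou's lemma.
\end{proof}

\begin{proposition}\label{pro:ill}
Let $d_1\ge16n$. There are $A,c>0$, depending on $n$ and an upper bound for $\kappa$, such that for all $\tau\ge D$ and $N\ge1$,
\[
 \Prob\{|U_\tau|\ge N,\ M\le e^\tau\}\le e^{-c\tau N}.
\]
\end{proposition}

\begin{proof}
We first bound $W$ from below. The form $f_\s$ is a standard Gaussian vector for the Bombieri--Weyl norm. In our coordinates this norm is
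\[
 \|P\|^2=\frac{(d_\s+n)!}{d_\s!\,\pi^nd^n}\int_{\C^n}\frac{|P(z)|^2\,dz}{(1+|z|^2/d)^{d_\s+n+1}}\le C\int_{\C^n}|P|^2e^{-\ell/\kappa}\,dz .
\]
Let $|x|\le r$, and let $h$ attain $\rho=\rho(x|Y)>0$. Both $\rho$ and $|\nabla h(x)|$ are at most $e^{CD}$. So any $1$-jet of norm one at $x$ is the jet of $P=h^2l$ for an affine function $l$ whose coefficients are at most $e^{CD}\rho^{-3}$. This $P$ has degree at most $d_1$ and vanishes to second order on $Y$. By~\eqref{eq:poly}, $\|P\|\le e^{CD}\rho^{-3}$.

The conditional variance of a linear functional of $f_\s$, given the $1$-jets on $Y$, is its squared norm on the subspace where these jets vanish. Hence the conditional covariance matrix of the $1$-jet of $f_\s$ at $x$ is at least $(e^{-CD}\rho^3)^2$ times the identity.

By~\eqref{eq:G}, $G(x,u)$ is the image of the $1$-jets of the independent $f_\s$ under a matrix that contains an $m\times m$ identity block. So its conditional covariance obeys the same bound. Since $m\le2n$, successive conditioning gives
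\[
 W(\zeta_1,\ldots,\zeta_p)\ge\prod_{j=1}^pe^{-CD}\rho(x^j|x^1,\ldots,x^{j-1})^{6n}.
\]

On the event in question, take the first $p=\lceil N/C_2\rceil$ points from Proposition~\ref{pro:select}. Their term in Lemma~\ref{le:rice} is at least
\[
 e^{-CDp}\prod_jJ(\zeta_j)^{-1/2}\ge e^{(A/2-C)\tau p}.
\]
For large $A$, Markov's inequality bounds the probability by $e^{-\tau p}$.
\end{proof}

\subsection{Resampling distant coefficients}

Expand the $f_\s$ in the original homogeneous coordinates. Represent $a$ by a unit vector and put $\bar a:=(|a_0|,\ldots,|a_n|)$. For a constant $K\ge6$ define
\[
 I(a,r):=\big\{(\s,\alpha)\ \big|\ \|\sqrt{\alpha/d_\s}-\bar a\|\le Kr/\sqrt d\big\},
\]
where the square root is taken in each coordinate. Let $f'$ arise from $f$ by resampling independently the coefficients with indices outside $I(a,r)$. Let $f''$ arise by doing this for $f_s$ only. Write $\cG$ for the event that the pair in question, $(f,f')$ or $(f,f'')$, satisfies the hypotheses of Lemma~\ref{le:perturb}.

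\begin{lemma}\label{le:resample}
If $K$ is large enough, then $\Prob(\cG^c)\le C\exp(-ce^D)$. The required $K$ depends on $n,B,\kappa$ for $f'$, and only on $n,B$ for $f''$.
\end{lemma}

\begin{proof}
A point $z\in\C^n$ of the chart with $|z|\le3r$ has a homogeneous representative $\hat z$ with $\|\hat z\|^2=1+|z|^2/d$ and $\|\hat z/\|\hat z\|-a\|\le6r/\sqrt d$. Let $\alpha$ be multinomial with $d_\s$ trials and probabilities $p_i=|\hat z_i|^2/\|\hat z\|^2$. Then
\[
 \E|f_\s(z)-f'_\s(z)|^2=2\|\hat z\|^{2d_\s}\Prob\{(\s,\alpha)\notin I(a,r)\}.
\]
Chernoff's bound and the inequality $x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$ give
\[
 \Prob\{|\sqrt{\alpha_i}-\sqrt{d_\s p_i}|>t\}\le2e^{-t^2}.
\]
Therefore
\[
 \E|f_\s(z)-f'_\s(z)|^2\le C\exp\Big(9D-\frac{d_\s(K-6)^2D}{(n+1)d}\Big).
\]
By Cauchy's estimates, the $C^2$ norm on $|x|\le r$ is at most $C$ times the $L^2$ norm on the complex ball $|z|\le3r$. For large $K$, the mean square of the latter norm is at most $e^{-(2B+1)D}$. A centered Gaussian vector $V$ in a Hilbert space satisfies $\E\exp(\|V\|^2/(4\E\|V\|^2))\le2$. Together with~\eqref{eq:M} this proves the claim. For $f''$ only the degree $d_s=d$ occurs.
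\end{proof}

\subsection{Moments on a ball}

\begin{proposition}\label{pro:local}
Let $\psi$ be admissible for $(a,r)$ and let $K$ be large enough. If $d_1\ge16n$, then, with constants depending on $n$ and an upper bound for $\kappa$,
\begin{align}
 \E\exp\big(c\,r^{n+2-k}|X(f,\psi)|\big)&\le\exp(Cr^{2n+2}),\label{eq:a}\\
 \E\exp\big(c\,r^{n+2-k}|X(f,\psi)-X(f',\psi)|\big)&\le1+Ce^{-cr^2}.\label{eq:b}
\end{align}
For arbitrary degrees and $r^2\ge\log\kappa$, with $K,c,C$ depending only on $n$,
\begin{equation}\label{eq:c}
 \|X(f,\psi)\|_{L^{4n}}\le Cr^{2n},\qquad\|X(f,\psi)-X(f'',\psi)\|_{L^{4n}}\le Ce^{-cr^2}.
\end{equation}
\end{proposition}

\begin{proof}
By Jensen's inequality it suffices to prove the estimates with $S$ from~\eqref{eq:S} in place of $r^{n-k}X$. Note that $|S|\le C|\cP|$.

For small $c$, \eqref{eq:split} and Proposition~\ref{pro:ill} give
\[
 \E[e^{2cD|\cP|};\,M\le e^\tau]\le e^{C\tau^{n+1}}\qquad(\tau\ge D).
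\]
Split according to the least $\tau\in\{D,D+1,\ldots\}$ with $M\le e^\tau$. The Cauchy--Schwarz inequality and~\eqref{eq:M} yield
\begin{equation}\label{eq:P}
 \E e^{cD|\cP|}\le e^{CD^{n+1}}+C\sum_{\tau=D+1,D+2,\ldots}\exp(C\tau^{n+1}-e^{2\tau-2}/8)\le e^{C'D^{n+1}} .
\end{equation}
This proves~\eqref{eq:a}.

For small $c$, Proposition~\ref{pro:ill} also gives $\E[e^{cD|U_D|};M\le e^D]\le1+Ce^{-cD}$. Decrease $c$ further. By Lemma~\ref{le:perturb} and the Cauchy--Schwarz inequality, the event $\cG$ then contributes at most $1+Ce^{-cD}$ to $\E e^{cD|S(f)-S(f')|}$. By H\"older's inequality, \eqref{eq:P}, and Lemma~\ref{le:resample}, its complement contributes at most $C\exp(CD^{n+1}-ce^D)\le C'e^{-D}$. This proves~\eqref{eq:b}.

For~\eqref{eq:c} we use Lemma~\ref{le:rice} with $p=1$ only. An affine function whose $1$-jet at a point $|x|\le r$ has norm one has Bombieri--Weyl norm at most $Cr\sqrt\kappa$. Hence $W(\zeta)\ge(Cr\sqrt\kappa)^{-m}\ge e^{-CD}$. So there is $A=A(n)$ with
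\[
 \Prob\{U_\tau\ne\emptyset\}\le e^{-\tau}\qquad(\tau\ge D).
\]
By~\eqref{eq:split} and~\eqref{eq:M}, $\Prob\{|\cP|>C\tau^n\}\le Ce^{-\tau}$. Thus the $L^{8n}$ norm of $|\cP|$ is at most $CD^n$. By Lemmas~\ref{le:perturb} and~\ref{le:resample}, $|S(f)-S(f'')|\le e^{-2D}$ outside an event of probability $Ce^{-D}$. H\"older's inequality completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{se:proof}

In this section constants depend on $n$ and an upper bound for $\kappa$. We write $X:=X(f,1)$ and
\[
 \varphi_k^*(\lambda):=\lambda^2\quad(|\lambda|\le1),\qquad\varphi^*_k(\lambda):=|\lambda|^{(n+2)/(n+2-k)}\quad(|\lambda|\ge1).
\]

\subsection{A decomposition into scales}\label{se:dec}

Let $1\le r_0\le\sqrt d/K$ and $r_j:=2^jr_0$. Let $j_*$ be the first index with $Kr_j\ge2\sqrt d$. Then $r_{j_*}\le\sqrt d$, and $I(a,r_{j_*})$ contains all indices. For $j\le j_*$ choose a maximal $r_j/(4\sqrt d)$-separated set $\cN_j\subset\proj^n$. We have $|\cN_j|\le Cd^{n/2}r_j^{-n}$. Assign to each $a\in\cN_j$ a nearest point $a'\in\cN_{j+1}$. Then $I(a,r_j)\subset I(a',r_{j+1})$.

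Normalize the functions $(2-4\sqrt d\operatorname{dist}(\cdot,a)/r_0)_+$, $a\in\cN_0$, to a partition of unity $(\psi_{0,a})$. Recursively put $\psi_{j+1,b}:=\sum_{a'=b}\psi_{j,a}$. At each point only a bounded number of the $\psi_{0,a}$ are nonzero. So $\psi_{j,a}$ is admissible for $(a,r_j)$, with a suitable $L_0=L_0(n)$.

Put $X_{j,a}:=X(f,\psi_{j,a})$, and let $\E_{j,a}$ denote conditional expectation given the coefficients indexed by $I(a,r_j)$. Telescoping gives
\begin{equation}\label{eq:dec}
 X-\E X=\sum_{a\in\cN_0}V_a+\sum_{j<j_*}\sum_{a\in\cN_j}Y_{j,a},
\end{equation}
where
\[
 V_a:=\E_{0,a}X_{0,a}-\E X_{0,a},\qquad Y_{j,a}:=\E_{j+1,a'}X_{j,a}-\E_{j,a}X_{j,a}.
\]
All terms are centered. Moreover, $Y_{j,a}$ is a conditional expectation of $X(f,\psi_{j,a})-X(f',\psi_{j,a})$, where $f'$ is resampled outside $I(a,r_j)$.

The map $a\mapsto\bar a$ identifies at most $2^{n}$ points. So each index set $I(a,r_j)$ meets only a bounded number of the others at the same level. Each sum over $a$ in~\eqref{eq:dec} therefore splits into at most $N_0=O(1)$ sums of independent variables.

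\subsection{Upper bounds}

\begin{proposition}\label{pro:mgf}
For $\Phi=\Phi_k$ or $\Phi_k^+$ and all $\lambda\in\R$,
\[
 \log\E e^{\lambda(X-\E X)}\le Cd^{n/2}\varphi_k^*(\lambda).
\]
\end{proposition}

\begin{proof}
Put $r_0:=C_0\max(1,|\lambda|)^{1/(n+2-k)}$ with $C_0$ large.

Suppose first that $r_0>\sqrt d/K$. By~\eqref{eq:bezout} we have $|X|\le Cd^{(n+k)/2}\le Cd^{n/2}r_0^k$, which proves the claim for $|\lambda|\ge1$. For $|\lambda|\le1$, both $d$ and $X$ are bounded. We then use that any centered $Y$ satisfies
\begin{equation}\label{eq:small}
 \E e^{\lambda Y}\le1+\lambda^2\,\E e^{|Y|}\qquad(|\lambda|\le1).
\end{equation}

Now let $r_0\le\sqrt d/K$, which forces $d_1\ge16n$ if $C_0$ is large. Apply H\"older's inequality to~\eqref{eq:dec}. Give the exponent $2N_0$ to each independent family of the $V_a$, and $N_02^{j+2}$ to each family of the $Y_{j,a}$. This yields
\[
 \log\E e^{\lambda(X-\E X)}\le\sum_a\log\E e^{2N_0\lambda V_a}+\sum_{j,a}\log\E e^{N_02^{j+2}\lambda Y_{j,a}} .
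\]
Since $n+2-k\ge2$, we have $N_02^{j+2}\max(1,|\lambda|)\le c\,r_j^{n+2-k}$ for large $C_0$. So~\eqref{eq:a} and~\eqref{eq:b} apply, by Jensen's inequality.

For $|\lambda|\ge1$, each term of the first sum is at most $Cr_0^{2n+2}$, and each term of the second is at most $C$. The total is at most $Cd^{n/2}r_0^{n+2}$, as required. For $|\lambda|\le1$ the radius $r_0$ is constant, and~\eqref{eq:small} bounds every term by $C\lambda^2$. There are at most $Cd^{n/2}$ terms.
\end{proof}

Markov's inequality and optimization over $\lambda$ give
\begin{equation}\label{eq:tail}
 \Prob\{|\Phi(Z,1)-\E\Phi(Z,1)|\ge t\,d^{k/2}\}\le2\exp(-c\,d^{n/2}\varphi_k(t)).
\end{equation}
This is the upper bound of Theorem~\ref{th:main} for $\mu_{k-s}$. The probability vanishes for $t>Cd^{k/2}$ by~\eqref{eq:bezout}. If $n-s$ is even, then $\chi(Z)=\sum_k\mu_{k-s}(Z)$ and $\varphi_k^*\le\varphi_n^*$. By H\"older's inequality, Proposition~\ref{pro:mgf} then also holds for $X=\chi(Z)$ with $k=n$, and so do its consequences.

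\subsection{Changing the ensemble}

Expand a Kostlan form of degree $d$ in spherical harmonics that are orthonormal for the uniform probability measure on $S^n$. The coefficients are independent. For $l\le d$ with $l\equiv d\bmod2$, there are $h_l\asymp(l+1)^{n-1}$ coefficients of degree $l$, each of variance $v_l$.

The Funk--Hecke formula for the kernel $\langle x,y\rangle^d$ gives $v_{l+2}/v_l=(d-l)/(d+l+n+1)$. The first variance, $v_0$ or $v_1$, is the mean of $x_0^d$ or $x_0^{d+1}$ over $S^n$, which is of order $d^{-n/2}$. Hence
\begin{equation}\label{eq:vl}
 v_l\ge c\,d^{-n/2}e^{-Cl^2/d}\qquad(l\le d/2).
\end{equation}

Multiplying each $v_l$ by a factor $\eta_l>0$ produces another invariant centered Gaussian ensemble. Its parameter $\delta$ is the mean of $l(l+n-1)/n$ with weights proportional to $\eta_lh_lv_l$. Its relative entropy with respect to the Kostlan law is
\[
 H=\tfrac12\sum_lh_l(\eta_l-1-\log\eta_l).
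\]
Note that $\sum h_lv_l=1$, and $\delta=d$ if all $\eta_l=1$.

\begin{lemma}\label{le:tilt}
Let $d\ge2$. The constants below depend only on $n$.
\begin{itemize}
\item[(i)] For $0<\varepsilon\le1/2$, one can reach $\delta\ge(1+c\varepsilon)d$ by multiplying the variances of at most $Cd^{n/2}$ coefficients by $1-\varepsilon$. Then $H\le C\varepsilon^2d^{n/2}$.
\item[(ii)] For $1\le\theta\le cd$, one can reach $\delta\ge(1+\theta)d$ with $H\le C\theta^{(n+2)/2}d^{n/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $\eta_l=1-\varepsilon$ if $l(l+n-1)/n\le d/2$, and $\eta_l=1$ otherwise. The affected degrees have total weight $\omega\ge c$. This follows from~\eqref{eq:vl} for large $d$, and for bounded $d$ from the fact that the lowest degree is affected. Then
\[
 \delta\ge d\,\frac{1-\varepsilon\omega/2}{1-\varepsilon\omega}\ge(1+\varepsilon\omega/2)\,d .
\]

(ii) Let $l_0^2=2n(1+\theta)d$, so that $2l_0\le d/2$. Summing~\eqref{eq:vl} over $l_0\le l\le2l_0$ shows that $\eta:=\sum_{l\ge l_0}h_lv_l\ge e^{-C\theta}$. Take $\eta_l=\eta$ for $l<l_0$, and $\eta_l=1$ otherwise. Now at least half of the weight lies on $l\ge l_0$. Hence $\delta\ge l_0^2/(2n)=(1+\theta)d$, and $H\le Cl_0^n\theta$.
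\end{proof}

\subsection{Lower bounds}

Let $\Phi=\Phi_k$ and $d\ge C$. Put $Y:=(-1)^{(k-s)/2}(X-\E X)$ and $\cL(\lambda):=\log\E e^{\lambda Y}$. By~\eqref{eq:B}, the quantity $|\E\mu_{k-s}|$ is a positive combination of the products
\[
 \prod_\s\delta_\s^{1/2}(\delta_\s-1)^{\nu_\s},\qquad\textstyle\sum_\s\nu_\s=(k-s)/2 .
\]
So if $Q$ is a product of invariant ensembles with $\delta_\s\ge(1+\theta)d_\s$, then
\begin{equation}\label{eq:shift}
 \E_QY\ge c\,d^{n/2}\big((1+\theta)^{k/2}-1\big).
\end{equation}
This also holds for $X=\chi(Z)$ and $k=n$. Indeed, in the region $\delta_\s\ge d_\s$, each partial derivative of a lower coefficient $|\E\mu_{k-s}|$ is $O(1/d)$ times the corresponding derivative of $|\E\mu_{n-s}|$.

Jensen's inequality gives $\cL(\lambda)\ge\lambda\,\E_QY-H$, where $H$ is the relative entropy of $Q$. For $0\le\lambda\le1$ use Lemma~\ref{le:tilt}(i) with $\varepsilon$ a small multiple of $\lambda$. For $\lambda\ge C$ use (ii) with $\theta^{(n+2-k)/2}$ a small multiple of $\lambda$. In between use that $\cL$ is increasing. We obtain
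\[
 \cL(\lambda)\ge c_1d^{n/2}\varphi_k^*(\lambda)\qquad(0\le\lambda\le c\,d^{(n+2-k)/2}).
\]

Let $Cd^{-n/4}\le t\le c\,d^{k/2}$, and define $\lambda>0$ by $c_1\varphi_k^*(\lambda)=2\lambda t$. Then $\lambda$ lies in the above range and $\varphi_k^*(2\lambda)\asymp\lambda t\asymp\varphi_k(t)$. In particular, $\cL(\lambda)-\log2\ge\lambda t\,d^{n/2}$. The Paley--Zygmund inequality and Proposition~\ref{pro:mgf} give
\[
 \Prob\{Y\ge t\,d^{n/2}\}\ge\Prob\{e^{\lambda Y}\ge\tfrac12e^{\cL(\lambda)}\}\ge\tfrac14e^{-\cL(2\lambda)}\ge\tfrac14e^{-Cd^{n/2}\varphi_k(t)} .
\]
Smaller values of $t$ follow by monotonicity. This completes the proof of Theorem~\ref{th:main}.\qed

\subsection{Normal approximation and Betti numbers}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
Theorem~\ref{th:main} with $t=d^{-n/4}$ gives $\Var X\ge c\,d^{n/2}$. Use~\eqref{eq:dec} with $r_0^2=C\log d$. By~\eqref{eq:b}, the double sum has $L^2$ norm at most $Cd^{n/2}e^{-cr_0^2}\le d^{-n}$. Its effect on the Kolmogorov distance is $O(d^{-n/4})$ by Chebyshev's inequality.

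By~\eqref{eq:a}, $\|V_a\|_{L^3}\le Cr_0^{2n}$. The $V_a$ have a dependency graph of bounded degree. Chen and Shao~\cite[Theorem~2.7]{CS} proved that a sum of $N$ such centered variables, with total variance one and third absolute moments at most $\theta$, has Kolmogorov distance $O(N\theta)$ from the normal law. Here $N\theta\le Cd^{n/2}r_0^{6n}d^{-3n/4}$. For $\chi(Z)$, add the decompositions of the $\mu_{k-s}(Z)$ and argue in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:betti}]
We have $\E\Phi_k^+(Z,1)\le Cd^{k/2}$. This follows from~\eqref{eq:a} with $r=1$ and a partition of unity, or from~\eqref{eq:bezout} if $d$ is bounded. For $t\ge C$, Lemma~\ref{le:betti} shows that $b(Z)\ge t\,d^{n/2}$ forces some $\Phi_k^+(Z,1)$ to exceed its mean by $ct\,d^{k/2}$. The upper bounds now follow from~\eqref{eq:tail}. For even $n-s$, the lower bound follows from $b(Z)\ge|\chi(Z)|$ and Theorem~\ref{th:main}.

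For the remaining lower bound, let $T_j$ be the Chebyshev polynomials and consider
\[
 T_{d_\s}(x_\s)=0\quad(\s<s),\qquad\sum_{i=s}^n(1-T_d(x_i))=\tfrac12 .
\]
This system defines at least $c\,d^n$ disjoint spheres of dimension $n-s$ inside $[-\frac12,\frac12]^n$. Along them the gradients of the equations are orthogonal and have length at least $cd$. So these components persist under all perturbations of Bombieri--Weyl norm at most $e^{-Cd}$.

The homogenized system has norm at most $e^{Cd}$. After scaling it, we obtain a ball of radius $e^{-C'd}$, inside the unit ball of the space of systems, on which $b(Z)\ge c\,d^n$. This space has dimension at most $Cd^n$, so the ball has probability at least $e^{-C''d^{n+1}}$.
\end{proof}

\section{Systems of arbitrary degrees}\label{se:var}

We prove Theorem~\ref{th:var}. Constants now depend only on $n$, and $\mu=\mu_{k-s}(Z)$.

\medskip\noindent\emph{Lower bound.} Change only the law of $f_1$, using Lemma~\ref{le:tilt}(i) with $\varepsilon=d_1^{-n/4}/2$. By~\eqref{eq:B}, the new law $Q$ satisfies $\E_Q\mu/\E\mu\ge1+c\varepsilon$. Its density with respect to the old law has second moment $(1-\varepsilon^2)^{-N/2}\le C$, where $N\le Cd_1^{n/2}$ is the number of altered coefficients. The Cauchy--Schwarz inequality gives $\Var(\mu/\E\mu)\ge c\varepsilon^2$.

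\medskip\noindent\emph{Upper bound.} We use induction on $s$. Let $\E'$ denote conditional expectation given $f_1,\ldots,f_{s-1}$. By~\eqref{eq:kin} and the invariance of $f_s$,
\[
 \E'\mu=\sum_i\mu_i(\mZ(f_1,\ldots,f_{s-1}))\;\E\mu_{k-s-i}(\mZ(f_s)).
\]
The expectations of all summands have the same sign. So the induction hypothesis gives $\Var(\E'\mu)\le Cd_1^{-n/2}(\E\mu)^2$. For $s=1$ this variance is zero.

It remains to estimate $X-\E'X$. Put
\[
 \vartheta:=\prod_{\s<s}(d_\s/d)^{1/2}\ge\kappa^{-(n-1)/2},
\]
so that $|\E X|\asymp d^{n/2}\vartheta$ by~\eqref{eq:order}. Let $r_0^2=1+\log\kappa$. If $r_0>\sqrt d/K$, then $d$ is bounded and there is nothing to prove. Otherwise apply the decomposition~\eqref{eq:dec} to the coefficients of $f_s$, conditionally on the other equations. Its terms are conditionally centered, and each level splits into $N_0$ conditionally independent families.

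Let $Y$ be a term of level $j$, counting the $V_a$ as level $0$. It vanishes unless every $\mZ(f_\s)$ with $\s<s$ meets the ball $|x|\le r_j$ of the corresponding chart. Put $\varrho:=r_j(d_\s/d)^{1/2}$. If $\varrho\le1$, then
\[
 \E\max_{|x|\le r_j}|f_\s(x)-f_\s(0)|\le\sum_{\alpha\ne0}\frac{\varrho^{|\alpha|}}{\sqrt{\alpha!}}\le C\varrho .
\]
This maximum is independent of the standard normal variable $f_\s(0)$. So $f_\s$ has a zero in the ball with probability at most $C\varrho$, and this bound is trivial for $\varrho>1$. Hence $\Prob\{Y\ne0\}\le Cr_j^n\vartheta$, and H\"older's inequality gives
\[
 \E Y^2\le\|Y\|_{L^{4n}}^2(Cr_j^n\vartheta)^{1-1/(2n)}\le Cr_j^n\vartheta\kappa^{1/4}\|Y\|_{L^{4n}}^2 .
\]
Level $j$ has at most $Cd^{n/2}r_j^{-n}$ terms. Summing over the levels with~\eqref{eq:c}, we obtain
\begin{align*}
 \E(X-\E'X)^2&\le Cd^{n/2}\vartheta\kappa^{1/4}\Big(r_0^{2n}+\sum_je^{-cr_j^2}\Big)^2\\
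 &\le Cd^{n/2}\vartheta\kappa^{1/2}.
\end{align*}
Since $d^{n/2}\vartheta\ge d_1^{n/2}\kappa^{1/2}$, this is at most $Cd_1^{-n/2}(\E X)^2$. The induction is complete.

Finally, let $n-s$ be even. By~\eqref{eq:order} and the bounds just proved, the mean and the standard deviation of $\mu_{k-s}$ for $k<n$ are $O(1/d)$ times those of $\mu_{n-s}$. The statement about $\chi(Z)$ follows.\qed

\end{document}
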